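\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Rep}{Rep}
\newcommand{\Rn}{R^{\mathrm{nor}}}
\newcommand{\Ru}{R^{\mathrm{univ}}}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\s}{\mathfrak s}
\newcommand{\ga}{\mathfrak a}
\newcommand{\ad}{\triangleleft}
\newcommand{\ot}{\otimes}
\newcommand{\rr}{\mathbf r}

\title[Irreducibility of tensor products]{Irreducibility of tensor products over quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

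\begin{abstract}
We study tensor products of arbitrary irreducible finite-dimensional modules over a quantum affine algebra of any type. If no $R$-matrix between two of the factors has a pole, the tensor product is semisimple and decomposes like a tensor product of irreducible modules over a semisimple Lie algebra. It is irreducible unless two of its prime factors lie in the same exceptional family. Each such family is indexed by the non-trivial irreducible modules of a simple Lie algebra. No factor is assumed to be real.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

This paper concerns tensor products of irreducible finite-dimensional modules over a quantum affine algebra $U=U'_q(\mathfrak g)$, twisted or untwisted. Two such modules have a normalized $R$-matrix
$$\Rn_{M,N}(z):M\ot N_z\to N_z\ot M,$$
which is rational in $z$. We call $M$ and $N$ \emph{compatible} if neither $\Rn_{M,N}(z)$ nor $\Rn_{N,M}(z)$ has a pole at $z=1$.

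Akasaka and Kashiwara \cite{AK} predicted that a tensor product of fundamental representations is irreducible exactly when its factors are pairwise compatible. They proved this in types $A^{(1)}_n$ and $C^{(1)}_n$, and it is now known in all types (\cite{K}, see also \cite{C,FM,VV}). Kang, Kashiwara, Kim and Oh \cite{KKKO} extended the criterion to $M\ot N$ when $M$ is \emph{real}, that is, when $M\ot M$ is irreducible. Some restriction is necessary, since Leclerc \cite{L} found a module which is compatible with itself and is not real. When neither factor is real, there seems to have been no general description of when the criterion fails, or of what happens when it does.

We give such a description here. An irreducible module is \emph{prime} if it is non-trivial and is not a tensor product of two non-trivial modules. Every irreducible module is a tensor product of primes. We call an irreducible module \emph{isotropic} if it is compatible with itself but is not real.

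\begin{main}\label{main}
The isomorphism classes of isotropic primes are partitioned into families. To each family $\F$ are attached a finite-dimensional simple Lie algebra $\s_\F$ and a bijection $P\mapsto E(P)$ from $\F$ onto the set of isomorphism classes of non-trivial finite-dimensional irreducible $\s_\F$-modules. They have the following properties.
\begin{enumerate}
\item Two members of a family are compatible with exactly the same irreducible modules. In particular they are compatible with each other.
\item Let $P_1,\dots,P_l$ be primes such that $P_\nu$ and $P_\mu$ are compatible for $\nu\ne\mu$. Then $P_1\ot\cdots\ot P_l$ is semisimple, and
$$\End_U(P_1\ot\cdots\ot P_l)\cong\bigotimes_\F\End_{\s_\F}\Bigl(\bigotimes_{\nu:\,P_\nu\in\F}E(P_\nu)\Bigr).$$
\item A tensor product of primes is irreducible if and only if its factors are pairwise compatible and no two of them lie in the same family.
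\end{enumerate}
\end{main}

We obtain the following further statements.

\begin{claim}
A tensor product of pairwise compatible irreducible modules $M_1,\dots,M_l$ is semisimple. Its multiplicities are those of a tensor product of $l$ irreducible modules over a semisimple Lie algebra.
\end{claim}

\begin{claim}
Let $M$ be irreducible. The criterion ``$M\ot N$ is irreducible if and only if $M$ and $N$ are compatible'' holds for every irreducible $N$ exactly when $M$ has no isotropic prime as a tensor factor.
\end{claim}

Thus the criterion holds for every prime $M$ such that $\Rn_{M,M}(z)$ has a pole at $z=1$, although such a module is never real.

\begin{claim}
A tensor product $M_1\ot\cdots\ot M_l$ of irreducible modules is irreducible if and only if $M_\nu\ot M_\mu$ is irreducible for all $\nu<\mu$.
\end{claim}

This statement is due to Hernandez \cite{H1}. According to a remark in \cite{KLLPW}, the result of \cite{H1} requires all the factors but one to be real. We do not use it.

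\begin{claim}
The classes of the composition factors of the tensor powers of an isotropic prime $P\in\F$ determine a subring $\mathcal R(P)$ of the fraction field of the Grothendieck ring. It is isomorphic to the representation ring of the adjoint group of $\s_\F$. Two compatible isotropic primes $P,P'$ lie in the same family if and only if $\mathcal R(P)=\mathcal R(P')$.
\end{claim}

The proof starts from the observation that the coefficients of an endomorphism of $M\ot N$ generate the full matrix algebra of a tensor factor of $M$. This is a Skolem--Noether theorem for $U$, in the spirit of \cite{Ma}. Together with the device of \cite{KKKO} of moving a third module across $M\ot N$, it reduces the problem to isotropic primes. These generate a symmetric tensor category, to which we apply Deligne's theorem \cite{De}. The main difficulty is to exclude supergroups. A precedent for the symmetric structure is the imaginary Schur--Weyl duality of Kleshchev and Muth \cite{KM} for affine quiver Hecke algebras. Related semisimplicity questions are studied by Fujita and Hernandez \cite{FH}.

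We do not determine which simple Lie algebras occur; Leclerc's module gives $\mathfrak{sl}_2$. We also leave open whether the converse of (1) holds.

Section \ref{not} contains the notations and preliminary lemmas. In \S\ref{cons} we deduce the first three claims from Theorem \ref{main}. In \S\ref{red} we reduce Theorem \ref{main} and the fourth claim to an auxiliary theorem, which is proved in \S\ref{aux}. The appendices contain the calculation of tensor factors and a lemma on $\mathfrak{gl}(m|n)$.

\section{Notations}\label{not}

\subsection{Quantized affine algebras}
We use the conventions of \cite[\S1]{AK}. Let $\mathfrak g$ be an affine Kac--Moody algebra with simple coroots $h_i$ ($i\in I$). Let $P_{\rm cl}$ be the lattice dual to $\bigoplus\mathbb Zh_i$, and let $\alpha_i\in P_{\rm cl}$ be the image of the $i$-th simple root. The ground field $k$ is an algebraic closure of $\mathbb C(q)$. The algebra $U$ is generated by $e_i$, $f_i$ and the group-like elements $q(h)$. Among the latter, $t_i$ acts on the weight $\lambda$ by $q_i^{\langle h_i,\lambda\rangle}$, and
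\begin{equation}\label{cop}
\Delta(e_i)=e_i\ot t_i^{-1}+1\ot e_i,\qquad \Delta(f_i)=f_i\ot1+t_i\ot f_i.
\end{equation}
A \emph{module} is a finite-dimensional $U$-module with a weight decomposition indexed by $P_{\rm cl}$. The symbols $\End$ and $\Hom$ without a subscript refer to $k$-linear maps.

\begin{lemma}\label{slice}
Let $K\subset A\ot B$ be a submodule. The smallest subspace $A'$ with $K\subset A'\ot B$ is a submodule, and similarly on the other side. If $C\ne0$ and $\varphi\ot1_C$ or $1_C\ot\varphi$ is $U$-linear, then $\varphi$ is $U$-linear.
\end{lemma}

\begin{proof}
The space $A'$ is the image of the homomorphism which contracts $K$ with the appropriate dual of $B$. For the last assertion, apply this to the graph.
\end{proof}

\subsection{Finite-dimensional representations}
The Grothendieck ring $\mathcal K$ of the category of modules is a polynomial ring in the classes of the fundamental representations $V(\varpi_i)_a$ (\cite{FR}, and \cite{H2} in the twisted case). In particular, the factors of an irreducible tensor product may be permuted.

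\begin{lemma}\label{dual}
There is an exact contravariant functor $A\mapsto A^\vee$ such that $(A\ot B)^\vee\cong B^\vee\ot A^\vee$, and $M^\vee\cong M$ for every irreducible $M$.
\end{lemma}

\begin{proof}
The left dual of $V(\varpi_i)_a$ is $V(\varpi_{i^*})_{a/p^*}$, where $p^*$ is a constant and $i\mapsto i^*$ is a diagram automorphism fixing $0$ \cite[\S1.3, Appendix A]{AK}. Compose the left dual with the twist by this automorphism and the shift by $p^*$. By the characterization of $V(\varpi_i)$ in \cite[\S1.3]{AK}, the resulting functor fixes each $V(\varpi_i)_a$. Hence it induces the identity of $\mathcal K$.
\end{proof}

\subsection{$R$-matrices}
We use the following facts (\cite[Appendix A]{AK}, \cite{K}, \cite[\S2]{KKKO}). The universal $R$-matrix gives a homomorphism $\Ru_{A,B}(z):A\ot B_z\to B_z\ot A$ with entries in $k((z))$. It is functorial in $A$ and $B$, and
\begin{equation}\label{hex}
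\begin{split}
\Ru_{C,A\ot B}&=(1\ot\Ru_{C,B})(\Ru_{C,A}\ot1),\\
\Ru_{A\ot B,C}&=(\Ru_{A,C}\ot1)(1\ot\Ru_{B,C}).
\end{split}
\end{equation}
The highest weight space of an irreducible module $M$ is a line $ku_M$. For irreducible $M$ and $N$ we have $\Ru_{M,N}(z)=a_{M,N}(z)\Rn_{M,N}(z)$ with $a_{M,N}(z)\in k((z))^\times$. Here $\Rn_{M,N}(z)$ is rational, sends $u_M\ot u_N$ to $u_N\ot u_M$, and satisfies
\begin{equation}\label{unit}
\Rn_{N,M}(z^{-1})\Rn_{M,N}(z)=1.
\end{equation}

Let $A$ and $B$ be non-zero modules such that $\Ru_{A,B}(z)$ is a scalar multiple of a rational matrix. The leading Laurent coefficient of that matrix at $z=1$ is a non-zero homomorphism
$$\rr_{A,B}:A\ot B\to B\ot A,$$
defined up to a constant. We call the pair $(A,B)$ \emph{compatible} if $\rr_{A,B}$ is defined and invertible.

\begin{lemma}\label{R}
\begin{enumerate}
\item For irreducible $M$ and $N$ this agrees with the definition in the introduction, and so is symmetric. It holds if $M\ot N$ is irreducible.
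\item If $(C,A)$ and $(C,B)$ are compatible, then so is $(C,A\ot B)$, and so is $(C,A')$ for each non-zero subquotient $A'$ of a direct sum of copies of $A$.
\item Let $C$ and $A$ be irreducible, and let $(C,A\ot B)$ be compatible. Then $(C,A)$ and $(C,B)$ are compatible, and $\rr_{C,A\ot B}$ is proportional to $(1\ot\rr_{C,B})(\rr_{C,A}\ot1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\rr_{M,N}$ is invertible, it does not kill $u_M\ot u_N$. So $\Rn_{M,N}$ is regular and invertible at $z=1$. Now \eqref{unit} gives the equivalence. If $M\ot N$ is irreducible, the non-zero map $\rr_{M,N}$ is injective.

(2) This follows from \eqref{hex} and functoriality.

(3) The map $\rr_{C,B}$ is defined, by \eqref{hex} and the invertibility of $\Rn_{C,A}(z)$. By Lemma \ref{slice}, the image of $\rr_{C,A}$ is not contained in $A\ot C'$ for any proper subspace $C'$. Hence $(1\ot\rr_{C,B})(\rr_{C,A}\ot1)\ne0$. This product is therefore the leading coefficient $\rr_{C,A\ot B}$, and both factors are invertible.
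\end{proof}

In particular, two irreducible modules are compatible if and only if each prime factor of one is compatible with each prime factor of the other.

\subsection{Coefficients of homomorphisms}
Let $g:Y\ot N\to Y\ot N'$ be $U$-linear. We denote by $X(g)$ the smallest subspace of $\End(Y)$ such that $g\in X(g)\ot\Hom(N,N')$. We shall often use two remarks from linear algebra. A subspace $K\subset C\ot Y$ with $(1\ot g)(K\ot N)\subset K\ot N'$ is stable under $1\ot X(g)$. An endomorphism $\tau$ of $C\ot Y$ with $(\tau\ot1)(1\ot g)=(1\ot g)(\tau\ot1)$ commutes with $1\ot X(g)$.

Let $U$ act on $\End(Y)$ from the right by $a\ad x=\sum S(x_{(1)})\,a\,x_{(2)}$, where $S$ is the antipode. Then
\begin{equation}\label{leib}
(ab)\ad x=\sum(a\ad x_{(1)})(b\ad x_{(2)}).
\end{equation}
Since $g$ is $U$-linear,
$$\sum(S(x_{(1)})\ot1)\,g\,(x_{(2)}\ot1)=\sum(1\ot x_{(1)})\,g\,(1\ot S(x_{(2)})).$$
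Hence $X(g)$ is stable under $\ad$, and so is the subalgebra it generates. Subalgebras always contain $1$. The following result is proved in Appendix \ref{appA}.

\begin{prop}\label{factor}
Let $Y\ne0$ be a module and let $\ga\subset\End(Y)$ be a $\ad$-stable subalgebra. Suppose that $0$ and $Y$ are the only $\ga$-stable submodules. Then there is an isomorphism of modules $Y\cong Y_0\ot W$, with $Y_0$ irreducible, under which $\ga=1\ot\End(W)$. The pair $(Y,\ga)$ determines $W$ up to isomorphism.
\end{prop}

\begin{cor}\label{gen}
Let $P$ be prime, let $N$ be irreducible, and let $g\in\End_U(P\ot N)$ be non-scalar. Then $X(g)$ generates $\End(P)$.
\end{cor}

\begin{proof}
By Proposition \ref{factor}, $X(g)$ generates $k$ or $\End(P)$. In the first case $g\in1\ot\End_U(N)=k$.
\end{proof}

\section{Consequences of the main theorem}\label{cons}

In this section we assume Theorem \ref{main}. For each irreducible module we choose a factorization into primes. By (3), its factors are pairwise compatible, and the isotropic ones lie in distinct families.

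\begin{cor}
Let $M_1,\dots,M_l$ be irreducible, with $M_\nu$ and $M_\mu$ compatible for $\nu\ne\mu$. Then $M_1\ot\cdots\ot M_l$ is semisimple. There are a semisimple Lie algebra $\s$ (possibly zero) and irreducible $\s$-modules $E_\nu$ such that
$$\End_U(M_1\ot\cdots\ot M_l)\cong\End_\s(E_1\ot\cdots\ot E_l).$$
\end{cor}

\begin{proof}
By Lemma \ref{R}, all the prime factors are pairwise compatible. Let $\s$ be the sum of the $\s_\F$ for the families that occur. Let $E_\nu$ be the tensor product of the $E(P)$ for the isotropic prime factors $P$ of $M_\nu$. It is irreducible because these lie in distinct families. Now apply (2).
\end{proof}

\begin{cor}
Let $M$ be irreducible. Then $M\ot N$ is irreducible for every irreducible $N$ compatible with $M$ if and only if no isotropic prime is a tensor factor of $M$.
\end{cor}

\begin{proof}
If there is no such factor, the prime factors of $M$ and $N$ together satisfy the condition in (3). If $P$ is such a factor, then $P$ is compatible with $M$ by Lemma \ref{R}, and $M\ot P$ is reducible.
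\end{proof}

\begin{cor}
A tensor product of irreducible modules is irreducible if and only if the product of any two of its factors is irreducible.
\end{cor}

\begin{proof}
The condition in (3) involves only two prime factors at a time.
\end{proof}

\section{Reduction of the main theorem}\label{red}

We show in this section that Theorem \ref{main} follows from Theorem \ref{tann} below.

Call a list of irreducible modules $M_1,\dots,M_l$ \emph{admissible} if $M_\nu$ and $M_\mu$ are compatible for all $\nu,\mu$, including $\nu=\mu$. For $d\in\mathbb Z_{\ge0}^l$, let $\A_d$ be the full category of subquotients of finite direct sums of copies of $M_1^{\ot d_1}\ot\cdots\ot M_l^{\ot d_l}$. Let $\A=\bigoplus_d\A_d$ be the formal direct sum, with no morphisms between different degrees. It is an abelian monoidal category with an exact tensor product.

For $A\in\A_d$ and $B\in\A_{d'}$, the matrix
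$$\prod_{\nu,\mu}a_{M_\nu,M_\mu}(z)^{-d_\nu d'_\mu}\cdot\Ru_{A,B}(z)$$
is rational and regular at $z=1$, by \eqref{hex} and functoriality. Let $c_{A,B}$ be its value there. These maps are functorial and satisfy \eqref{hex}. Moreover $c_{B,A}c_{A,B}=1$, since this holds for the $M_\nu$ by \eqref{unit}. Thus $\A$ is a symmetric monoidal category. In particular, exterior powers $\Lambda^jA$ and Schur functors $S_\lambda A$ are defined in it. We call a non-zero $D\in\A_d$ a \emph{line} if $c_{D,D}=1$.

\begin{main}\label{tann}
For an admissible list there are a connected reductive group $G$ over $k$ and a fully faithful exact symmetric monoidal functor $\omega:\A\to\Rep G$ with the following properties.
\begin{enumerate}
\item The essential image of $\omega$ is closed under subobjects, and $\bigoplus\omega(M_\nu)$ is a faithful $G$-module.
\item Put $r_\nu=\dim\omega(M_\nu)$ and $F=\bigotimes\Lambda^{r_\nu}M_\nu$. Every $G$-module has the form $\omega(A)\ot\omega(F)^{-j}$ with $A\in\A$ and $j\ge0$.
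\item The degree is the weight of a central homomorphism $\mathbb G_m^l\to G$.
\item Let $(G_1,\omega_1)$ belong to a sublist. There is a surjection $G\to G_1$, unique up to conjugation, along which $\omega_1$ pulls back to the restriction of $\omega$ as a monoidal functor.
\end{enumerate}
\end{main}

In particular, the objects of $\A$ are semisimple modules, and the lines are the objects $D$ with $\dim\omega(D)=1$.

The first step of the reduction does not need Theorem \ref{tann}.

\begin{prop}\label{key}
Let $P$ be a prime compatible with an irreducible module $N$, and suppose that $P\ot N$ is reducible. Then every irreducible module compatible with $N$ is compatible with $P$. Moreover $P$ is isotropic.
\end{prop}

\begin{proof}
We have $(P\ot N)^\vee\cong N\ot P\cong P\ot N$. By Lemma \ref{dual}, an irreducible quotient of $P\ot N$ is therefore also a submodule. This gives a non-scalar $g\in\End_U(P\ot N)$, and $X(g)$ generates $\End(P)$ by Corollary \ref{gen}.

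Let $Y$ be irreducible and compatible with $N$. The map
$$\rho=(1\ot\rr_{Y,N})(\rr_{Y,P}\ot1)$$
is non-zero, so it is $\rr_{Y,P\ot N}$. By functoriality
\begin{equation}\label{rho}
\rho\,(1\ot g)=(g\ot1)\,\rho.
\end{equation}
Hence $\Ker\rho=(\Ker\rr_{Y,P})\ot N$ is stable under $1\ot g$. It follows that $\Ker\rr_{Y,P}$ is stable under $1\ot\End(P)$, so it has the form $Y'\ot P$. By Lemma \ref{slice}, $Y'$ is a proper submodule of $Y$. Thus $Y'=0$, and $Y$ is compatible with $P$.

Taking $Y=P$, we see that $P$ is compatible with itself. Suppose that $P$ is real. Then $\rr_{P,P}$ is a scalar, and \eqref{rho} shows that $g\ot1$ commutes with $\End(P)\ot1\ot1$. This gives $X(g)\subset k$, a contradiction.
\end{proof}

From now on we assume Theorem \ref{tann}. For an admissible list, let $\s$ be the derived algebra of the Lie algebra of $G$. For a simple ideal $\s_1\subset\s$, let $\Omega_{\s_1}\in\s_1\ot\s_1$ be the Casimir tensor. It acts with trace zero on a tensor product of two $G$-modules. It is non-zero there, and hence non-scalar, if $\s_1$ acts non-trivially on both.

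\begin{lemma}\label{ideal}
Let $P$ be an isotropic prime in an admissible list. Then exactly one simple ideal $\s(P)$ of $\s$ acts non-trivially on $\omega(P)$. If $P'$ is another isotropic prime in the list, then $P\ot P'$ is reducible if and only if $\s(P)=\s(P')$.
\end{lemma}

\begin{proof}
The $G$-module $\omega(P)$ is irreducible and its square is not. So some simple ideal acts non-trivially. Suppose that two ideals $\s_1\ne\s_2$ do. Their Casimir tensors give non-scalar elements $g_1,g_2\in\End_U(P\ot P)$ such that $g_2\ot1$ commutes with $1\ot g_1$ on $P^{\ot3}$. By Corollary \ref{gen}, $g_2$ commutes with $1\ot\End(P)$. Hence $g_2\in\End_U(P)\ot1=k$, a contradiction.

If $\s(P)=\s(P')$, the Casimir tensor is a non-scalar endomorphism of $\omega(P)\ot\omega(P')$. Otherwise this module is an outer tensor product of irreducible modules.
\end{proof}

For isotropic primes, write $P\sim P'$ if they are compatible and $P\ot P'$ is reducible. This relation is reflexive and symmetric. By Proposition \ref{key}, related primes are compatible with the same irreducible modules. If $P\sim P'\sim P''$, the three modules therefore form an admissible list, and Lemma \ref{ideal} gives $P\sim P''$. We define the \emph{families} to be the equivalence classes. Then Theorem \ref{main} (1) holds.

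Choose a member $P_\F$ of each family. Let $\s_\F$ be the Lie algebra $\s$ of the list consisting of $P_\F$ alone. It is simple by Lemma \ref{ideal} and faithfulness. Given $P\in\F$, take an admissible list of distinct primes containing $P_\F$ and $P$. Theorem \ref{tann} (4) identifies $\s(P)=\s(P_\F)$ with $\s_\F$ up to an inner automorphism. Let $E(P)$ be the resulting irreducible $\s_\F$-module $\omega(P)$. It is independent of the list, as we see by passing to the sublist $\{P_\F,P\}$.

\begin{lemma}
Parts {\rm(2)} and {\rm(3)} of Theorem \ref{main} hold.
\end{lemma}

\begin{proof}
In (2) the factors can be permuted by the invertible $R$-matrices. The distinct isotropic $P_\nu$, together with the chosen members of their families, form an admissible list by (1). Let $T$ be the product of all the isotropic factors. By Theorem \ref{tann}, $T$ is semisimple and $\End_U(T)=\End_G(\omega(T))$. Since $G$ is connected and its centre acts on $\omega(T)$ by scalars, Lemma \ref{ideal} identifies this algebra with the right-hand side of (2).

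Let $P$ be one of the remaining factors. It is compatible with each irreducible summand $N$ of $T$ by Lemma \ref{R}. Hence $P\ot N$ is irreducible by Proposition \ref{key}. Non-isomorphic summands give non-isomorphic products, because $\mathcal K$ is a domain. So $P\ot T$ is semisimple with the same multiplicities as $T$. Adding the remaining factors one at a time proves (2).

The factors of an irreducible tensor product are pairwise compatible by Lemma \ref{R} (1). Thus (3) follows from (2).
\end{proof}

It remains to show that $E$ is a bijection.

\begin{lemma}
If $P,P'\in\F$ and $E(P)\cong E(P')$, then $P\cong P'$.
\end{lemma}

\begin{proof}
Take the list formed by $P_\F$, $P$ and $P'$. Then $\omega(P)$ and $\omega(P')$ differ by a character of $G$. By Theorem \ref{tann} (2), there are lines $D,D'$ and an irreducible module $Y$ with $Y\cong D\ot P\cong D'\ot P'$. Let $\ga\subset\End(Y)$ be generated by all $X(g)$ with $g\in\End_U(Y\ot P)$.

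Since $\omega$ is fully faithful, $\End_U(D\ot P\ot P)=1\ot\End_U(P\ot P)$. By Corollary \ref{gen}, the first factorization of $Y$ gives $\ga=1\ot\End(P)$. In the same way the second gives $\ga=1\ot\End(P')$. Now use the uniqueness in Proposition \ref{factor}.
\end{proof}

\begin{lemma}
Every non-trivial irreducible $\s_\F$-module $E$ has the form $E(P')$ with $P'\in\F$.
\end{lemma}

\begin{proof}
Let $\A$, $G$ and $F$ belong to the list consisting of $P=P_\F$. The group $G$ acts on the algebra $\mathsf E=\End(E^*)$ through its adjoint group, and $E$ is the unique irreducible right $\mathsf E$-module. Choose a power $L$ of $F$ and an object $B\in\A$ with $\omega(B)=\mathsf E\ot\omega(L)$. By Theorem \ref{tann} (3), $B$ and $L$ have the same degree. The unit and the product of $\mathsf E$ give homomorphisms $\eta:L\to B$ and $m:B\ot B\to B\ot L$.

By an \emph{action} on a module $Y$ we mean a homomorphism $\mu:Y\ot B\to Y\ot L$ such that
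$$\mu(1\ot\eta)=1,\qquad(\mu\ot1_L)(1_Y\ot m)=(\mu\ot1_L)(1_Y\ot c_{L,B})(\mu\ot1_B).$$
Let $\A'$ and $G'$ belong to any admissible list containing $P$. If $Y$ is a homogeneous object of $\A'$, an action is the same as a $G'$-equivariant right $\mathsf E$-module structure on $\omega(Y)$.

The map $m$ is an action on $B$. Choose a minimal non-zero submodule $Y\subset B$ stable under $X(m)$. By Proposition \ref{factor}, $Y=Y_0\ot W$ and $m$ restricts to $1\ot\mu$. Here $\mu$ is an action on $W$, and $X(\mu)$ generates $\End(W)$. We prove the following statement.

\smallskip
$(*)$ \emph{If $D\in\A'$ is a line and $W'=D\ot W$ is a homogeneous object of $\A'$, then $\omega(W')\cong E$ as a right $\mathsf E$-module.}
\smallskip

Write $\omega(W')=Q\ot E$ for a vector space $Q$. The group $G'$ normalizes $\End(Q)\ot1$. Hence the exchange of the two copies of $Q$ in $\omega(W')^{\ot2}$ is $G'$-equivariant, and comes from some $\tau\in\End_U(W'\ot W')$. It commutes with the action on the second factor. So it commutes with $\End(W)$ acting on the last factor of $W'\ot D\ot W$. Therefore
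$$\tau\in\End_U(W'\ot D)\ot1_W=\End_U(W')\ot1_{W'}.$$
Applying $\omega$, we get $\dim Q=1$. This proves $(*)$. In this situation $G'$ acts on $\End(\omega(W'))$ as $G$ acts on $\End(E)$. So the derived Lie algebra of $G'$ acts on $\omega(W')$ through $\s_\F$, by the representation $E$.

By Lemma \ref{R}, $Y_0$ is compatible with $P$, hence with $Y$, and hence with itself. Take the list $P,Y_0$ and the line $D=\Lambda^rY_0$, where $r=\dim\omega(Y_0)$. Then $D\ot W\subset Y_0^{\ot(r-1)}\ot Y$ lies in $\A'$. By $(*)$ it is irreducible, and so $W$ is irreducible.

Lemma \ref{R} now shows in the same way that $W$ is compatible with $P$ and with itself. Hence $P$ and the prime factors of $W$ form an admissible list. Apply $(*)$ to this list, with $D$ trivial. By Lemma \ref{ideal}, exactly one prime factor $P'$ of $W$ is isotropic. It lies in $\F$, and $E(P')\cong E$.
\end{proof}

This completes the reduction of Theorem \ref{main} to Theorem \ref{tann}. We turn to the fourth claim. Let $P$ be an isotropic prime and put $r=\dim E(P)$. By Theorem \ref{tann}, $\Lambda^rP$ is the unique real composition factor of $P^{\ot r}$ up to isomorphism. Let $\mathcal R(P)$ be the $\mathbb Z$-span, in the fraction field of $\mathcal K$, of the elements
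$$[A]/[\Lambda^rP]^j\qquad(j\ge0,\ A\text{ a composition factor of }P^{\ot rj}).$$

\begin{prop}
For $P\in\F$, $\mathcal R(P)$ is a ring isomorphic to the representation ring of the adjoint group of $\s_\F$. Compatible isotropic primes $P,P'$ lie in the same family if and only if $\mathcal R(P)=\mathcal R(P')$.
\end{prop}

\begin{proof}
For any admissible list, $\omega(A)\ot\omega(F)^{-j}\mapsto[A]/[F]^j$ defines a homomorphism on the representation ring of $G$. It is injective in degree $0$, since for fixed $j$ the Grothendieck group of $\A_{j\deg F}$ embeds in $\mathcal K$.

For the list consisting of $P$, the centre of $G$ is the group of scalars. So the modules of degree $0$ are those of the adjoint group, which gives the first assertion. For the list $P,P'$, the two rings are therefore the images of the representation rings of the adjoint groups of $\s(P)$ and $\s(P')$. By injectivity they coincide exactly when $\s(P)=\s(P')$.
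\end{proof}

\begin{rem}
In type $A^{(1)}_n$ with $n$ large, Leclerc \cite{L} gives an irreducible module $M$ whose square has two non-isomorphic composition factors, one of them real. By Lemma \ref{dual}, $M\ot M$ is their direct sum. So $\rr_{M,M}^2\ne0$, and $M$ is compatible with itself by \eqref{unit}. Apply Theorem \ref{tann} to the prime factors of $M$. Then $\omega(M)^{\ot2}$ has two summands, one of dimension $1$. Hence $\dim\omega(M)=2$, and we obtain a family with $\s_\F=\mathfrak{sl}_2$.
\end{rem}

\section{Proof of Theorem \ref{tann}}\label{aux}

\subsection{Exterior powers}

\begin{prop}\label{rank}
Let $M$ be an irreducible module compatible with itself. Then $\Lambda^jM=0$ for large $j$.
\end{prop}

\begin{proof}
We work in the category $\A$ of the list $M$. The first step follows \cite{Da,Ha}. The assignment $s_\lambda\mapsto\dim S_\lambda M$ is a homomorphism from the ring of symmetric functions to $\mathbb Z$, non-negative on the Schur functions. By the Edrei--Thoma theorem \cite{Ed,Th}, such a homomorphism sends the generating series of the complete symmetric functions to
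$$e^{\gamma u}\prod_i\frac{1+y_iu}{1-x_iu}\qquad(\gamma,x_i,y_i\ge0).$$
If $\gamma>0$, or if infinitely many parameters are non-zero, it is positive on every $s_\lambda$. This is impossible. Indeed, if $f^\lambda$ is the number of standard tableaux of shape $\lambda$, then
$$\sum_{|\lambda|=d}f^\lambda\dim S_\lambda M=(\dim M)^d,\qquad\sum_{|\lambda|=d}f^\lambda\ge\sqrt{d!}\,.$$
So $\gamma=0$, and the numbers $m$ and $n$ of non-zero $x_i$ and non-zero $y_i$ are finite. Then $\dim S_\lambda M$ is the value of a hook Schur function \cite{BR}, and
\begin{equation}\label{hook}
S_\lambda M\ne0\quad\text{if and only if}\quad\lambda_{m+1}\le n.
\end{equation}
Every symmetric power of $M$ is non-zero, since it contains a power of $u_M$. Hence $m\ge1$. If $n=0$ we are done, so suppose that $n\ge1$.

We use the notation of Appendix \ref{appB}. By \eqref{hook} and (B1), there is an additive symmetric monoidal functor $\Phi:\mathcal P\to\A$ with $\Phi(V)=M$ which kills no non-zero object. Take $Z$ and $\sigma$ from Lemma \ref{super}. Choose a minimal non-zero submodule $Y\subset\Phi(Z)$ stable under $X(\Phi(\sigma))$, and write $\sigma$ again for the restriction of $\Phi(\sigma)$ to $Y\ot M$. It still satisfies the identities of Lemma \ref{super}. By Proposition \ref{factor},
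$$Y=Y_0\ot W,\qquad\sigma=1_{Y_0}\ot\sigma_W,$$
and $X(\sigma)$ generates $1\ot\End(W)$.

Put $\sigma'=c_{M,Y}^{-1}\,\sigma\,c_{M,Y}\in\End_U(M\ot Y)$. The identity $\sigma_1\sigma_2=\sigma_2\sigma_1$ says that $\sigma'\ot1$ and $1\ot\sigma$ commute on $M\ot Y\ot M$. Hence $\sigma'$ commutes with $\End(W)$, and $\sigma'=\sigma_0\ot1_W$ for some $\sigma_0\in\End(M\ot Y_0)$.

By Lemma \ref{R} (3), $c_{M,Y}=(1\ot b)(a\ot1)$ for isomorphisms
$$a:M\ot Y_0\to Y_0\ot M,\qquad b:M\ot W\to W\ot M.$$
On $Y_0\ot M\ot W$ we therefore have
$$a\sigma_0a^{-1}\ot1_W=1_{Y_0}\ot b^{-1}\sigma_Wb.$$
Both sides must have the form $1\ot\varphi\ot1$, and $\varphi\in\End_U(M)=k$ by Lemma \ref{slice}. Thus $\sigma=\pm1$.

If $\sigma=1$, Lemma \ref{super} (2) gives $Y\ot\Lambda^{m+1}M=0$. If $\sigma=-1$, it gives $Y\ot S_{(n+1)}M=0$. Both contradict \eqref{hook}, since $m,n\ge1$.
\end{proof}

\subsection{Construction of the group}
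Let $\A$ belong to an admissible list. We obtain duals by inverting determinants, as in \cite{DR,Gu}. For localization at real modules, compare \cite{KKOP}.

Suppose that $A\in\A_d$ satisfies $\Lambda^rA\ne0$ and $\Lambda^{r+1}A=0$. We then put $\det A=\Lambda^rA$. By Schur--Weyl duality there is a symmetric monoidal functor from the polynomial $GL_r$-modules to $\A$ which sends $k^r$ to $A$. This has two consequences. First, $\det A$ is a line. Second, in any symmetric monoidal category in which $\det A$ becomes invertible, $A$ has the dual $\Lambda^{r-1}A\ot(\det A)^{-1}$.

\begin{lemma}\label{det}
Every $A\in\A_d$ has a determinant, which is a tensor factor in $\A$ of a power of $F=\bigotimes_\nu\det M_\nu$.
\end{lemma}

\begin{proof}
By Proposition \ref{rank}, each $M_\nu$ has a determinant $\Lambda^{r_\nu}M_\nu$. The functor from the polynomial modules of $\prod GL_{r_\nu}$ then proves the lemma for direct sums of tensor products of the $M_\nu$.

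If $0\to A'\to A\to A''\to0$ is exact, then $\Lambda^jA$ has a filtration with quotients $\Lambda^iA'\ot\Lambda^{j-i}A''$. So if $A$ has a determinant, then $A'$ and $A''$ have determinants, and $\det A\cong\det A'\ot\det A''$.
\end{proof}

\begin{lemma}\label{line}
Let $D$ be a line. The functor $A\mapsto D\ot A$ on $\A$ is fully faithful, and each subobject of $D\ot A$ is $D\ot A'$ for a subobject $A'\subset A$.
\end{lemma}

\begin{proof}
Let $K\subset D\ot A$. We have $c_{D,D\ot A}=1_D\ot c_{D,A}$, and this map sends $D\ot K$ onto $K\ot D$. Hence $K\ot D=D\ot c_{D,A}(K)$. So $K$ is stable under $\End(D)\ot1$, and $K=D\ot A'$. By Lemma \ref{slice}, $A'$ is a submodule. Applying this to graphs gives fullness.
\end{proof}

Let $\T$ be the direct limit of the system $\A\to\A\to\cdots$ whose arrows are $F\ot-$. We write $A\ot F^{-j}$ for the object $A$ of the $j$-th copy. Since $c_{F,F}=1$, the symmetric monoidal structure extends to $\T$, and $F$ becomes invertible. By Lemma \ref{line}, $\T$ is abelian, $\End(\mathbf1)=k$, and $\A$ is a full subcategory closed under subobjects. By Lemma \ref{det}, all determinants are invertible in $\T$. Hence $\T$ is rigid, and each object is killed by some exterior power. It is generated by $\bigoplus M_\nu$ under tensor products, duals, direct sums and subquotients.

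Deligne's theorem \cite[7.1 and 6.20]{De} states that a finitely generated rigid symmetric abelian tensor category over an algebraically closed field of characteristic $0$, with $\End(\mathbf1)=k$ and with every object killed by an exterior power, is equivalent to $\Rep G$ for a linear algebraic group $G$. Let $\omega$ be such an equivalence for $\T$.

The $G$-module $\bigoplus\omega(M_\nu)$ generates $\Rep G$, so it is faithful. It is also semisimple. Hence the unipotent radical of $G$ is trivial, and $G$ is reductive.

The Grothendieck ring of $\T$ is a localization of a subring of $\mathcal K[x_1,\dots,x_l]$, where the variables record the degree. So it is a domain. The class $\xi$ of the regular representation of $G/G^0$ satisfies $\xi^2=|G/G^0|\,\xi$. Thus $\xi=|G/G^0|\cdot1$, which forces $G=G^0$.

This proves (1) and (2). The degree extends to a $\mathbb Z^l$-grading of $\T$ compatible with the tensor product, which gives (3). For a sublist, the functor $\T_1\to\T$ is fully faithful and its image is closed under subobjects. Any two fibre functors on $\T_1$ are isomorphic, since $k$ is algebraically closed. Hence (4) follows from \cite[Proposition 2.21]{DM}. This proves Theorem \ref{tann}, and with it Theorem \ref{main}.\qed

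\appendix

\section{Tensor factors}\label{appA}

Here we prove Proposition \ref{factor}. By \eqref{cop},
\begin{equation}\label{adj}
a\ad e_i=ae_i-e_it_iat_i^{-1},\qquad a\ad f_i=t_i^{-1}(af_i-f_ia).
\end{equation}
The algebra $\ga$ is stable under conjugation by the $q(h)$, so it is graded by $P_{\rm cl}$. Thus the torus $H=\Hom(P_{\rm cl},k^\times)$ acts on it.

\subsection{Simplicity of $\ga$}
We use a familiar argument on skew derivations (cf.\ \cite{GL}). The radical $J$ of $\ga$ is graded, and $J^N=0$ for some $N$. Let $\partial$ be $\ad e_i$ or $\ad f_i$. By \eqref{leib}, $J+\partial J$ is an ideal. For homogeneous $x_1,\dots,x_N\in J$, \eqref{leib} also gives
$$0=\partial^N(x_1\cdots x_N)\equiv\kappa\,[N]_i!\;\partial(x_1)\cdots\partial(x_N)\pmod J,$$
where $\kappa$ is a power of $q$. So $J+\partial J$ is nilpotent, and $\partial J\subset J$. By \eqref{adj}, $JY$ is then a submodule. It is proper and $\ga$-stable, so $J=0$.

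A central idempotent $p\in\ga$ is fixed by the connected group $H$. Hence $\partial(p)=2p\,\partial(p)$, and so $\partial(p)=0$. Thus $p$ is $U$-linear and $pY$ is an $\ga$-stable submodule. It follows that $p$ is $0$ or $1$.

Therefore $\ga$ is a matrix algebra. As a vector space $Y=Y_0\ot W$, with $\ga=1\ot\End(W)$.

\subsection{The module structures}
Lift the homomorphism $H\to PGL(W)$ to $GL(W)$. This makes $W$ and $Y_0=\Hom_\ga(W,Y)$ into $P_{\rm cl}$-graded spaces, compatibly with the grading of $Y$. We write $t_i$ for the corresponding operators on both.

By \eqref{adj}, the commutators with $e_i(1\ot t_i)$ and with $(t_i^{-1}\ot1)f_i$ preserve $\ga$. Every derivation of $\ga$ is inner, so these two operators lie in $\End(Y_0)\ot1+1\ot\End(W)$. Hence
\begin{equation}\label{split}
e_i=e_i'\ot t_i^{-1}+1\ot e_i'',\qquad f_i=f_i'\ot1+t_i\ot f_i''.
\end{equation}
Taking homogeneous components, we may assume that $e_i',e_i''$ have weight $\alpha_i$ and that $f_i',f_i''$ have weight $-\alpha_i$. Then
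$$[e_i,f_j]=[e_i',f_j']\ot t_i^{-1}+t_j\ot[e_i'',f_j''].$$
For $i\ne j$ the two terms have weights $0$ and $\alpha_i-\alpha_j\ne0$ on $W$. So both vanish. For $i=j$, the relation of $U$ shows that there is $\gamma_i\in k$ with
$$[e_i',f_i']=\frac{\gamma_it_i-t_i^{-1}}{q_i-q_i^{-1}},\qquad[e_i'',f_i'']=\frac{t_i-\gamma_it_i^{-1}}{q_i-q_i^{-1}}.$$

Take a homogeneous vector $0\ne v\in W$ with $e_i''v=0$ and $t_iv=q_i^nv$. Let $s$ be maximal with $f_i''^{\,s}v\ne0$. From $e_i''f_i''^{\,s+1}v=0$ we get
$$\sum_{j=0}^s\bigl(q_i^{n-2j}-\gamma_iq_i^{2j-n}\bigr)=0.$$
So $\gamma_i=q_i^{2n_i}$ with $n_i=n-s\in\mathbb Z$. Let $\lambda\in P_{\rm cl}$ satisfy $\langle h_i,\lambda\rangle=n_i$ for all $i$. Shift the weights of $W$ by $-\lambda$ and those of $Y_0$ by $\lambda$, and multiply $e_i'$ and $f_i''$ by $q_i^{-n_i}$. Then \eqref{split} still holds, and now $\gamma_i=1$.

The Serre elements are skew-primitive as a consequence of the weight relations alone \cite[Lemma 4.10]{J}. So each Serre relation on $Y$ is the sum of a term for $Y_0$ and a term for $W$. On $W$ these terms have weights $0$ and $\pm\bigl((1-\langle h_i,\alpha_j\rangle)\alpha_i+\alpha_j\bigr)$. The latter weight is non-zero, as we see by pairing with $h_i$. So both terms vanish.

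Thus $Y_0$ and $W$ are modules, and $Y=Y_0\ot W$ by \eqref{split}. A submodule $Y_0'\subset Y_0$ gives an $\ga$-stable submodule $Y_0'\ot W$, so $Y_0$ is irreducible.

\subsection{Uniqueness}
The action $\ad$ on $\ga$ coincides with the action $\ad$ on $\End(W)$. So it suffices to compare two module structures on a vector space $W$ which induce the same action on $\End(W)$. Their gradings differ by a shift. This shift is zero, because the weights of any module, counted with multiplicity, add up to zero. Let $e_i,f_i$ and $\bar e_i,\bar f_i$ be the two sets of operators. By \eqref{adj}, $(e_i-\bar e_i)t_i$ and $f_i-\bar f_i$ are central in $\End(W)$. They have non-zero weight, so they vanish.\qed

\section{The superalgebra $\mathfrak{gl}(m|n)$}\label{appB}

Let $m,n\ge1$, $V=k^{m|n}$ and $\mathfrak l=\mathfrak{gl}(m|n)$. Let $\mathcal P$ be the symmetric monoidal category of direct summands of finite sums of tensor powers of $V$, with even $\mathfrak l$-linear maps. We recall three facts. Weights are written $(a_1,\dots,a_m\,|\,b_1,\dots,b_n)$, and highest weights refer to the standard Borel subalgebra.

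\begin{itemize}
\item[(B1)] (\cite{BR,Se}) The module $V^{\ot d}$ is semisimple. Its endomorphism algebra is the quotient of the group algebra of the symmetric group by the blocks $\lambda$ with $\lambda_{m+1}>n$. There are no non-zero maps between different tensor powers.
\item[(B2)] (\cite{BR,Se}) Every dominant integral weight with $a_m\ge n$ and $b_n\ge0$ is the highest weight of a summand of some $V^{\ot d}$. The parity of a weight vector of $V^{\ot d}$ is that of $\sum b_j$.
\item[(B3)] (\cite{Kac}) If $a_i+b_j+m+1-i-j\ne0$ for all $i,j$, the irreducible module with this highest weight splits off from any finite-dimensional module in which it occurs and on which the even part $\mathfrak l_0$ acts semisimply.
\end{itemize}

For an endomorphism $\sigma$ of $Z\ot V$, let $\sigma_j$ denote $\sigma$ acting on $Z$ and the $j$-th copy of $V$ in $Z\ot V^{\ot d}$. It is defined by means of the symmetry of $\mathcal P$. Let $\mathrm{Sym}_d$ and $\mathrm{Alt}_d$ be the symmetrizer and the antisymmetrizer of $V^{\ot d}$ in $\mathcal P$.

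\begin{lemma}\label{super}
There are a non-zero summand $Z$ of a sum of copies of one tensor power of $V$ and an endomorphism $\sigma$ of $Z\ot V$ in $\mathcal P$ such that:
\begin{enumerate}
\item $\sigma^2=1$ and $\sigma_1\sigma_2=\sigma_2\sigma_1$;
\item $\mathrm{Alt}_{m+1}\prod_{j=1}^{m+1}(1+\sigma_j)=0$ and $\mathrm{Sym}_{n+1}\prod_{j=1}^{n+1}(1-\sigma_j)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $a=2(m+n)$. Let $\chi$ be the even one-dimensional $\mathfrak l_0$-module of weight $(a,\dots,a\,|\,a,\dots,a)$, and let
$$Z=U(\mathfrak l)\ot_{U(\mathfrak l_0)}\chi.$$
This module is finite-dimensional and $\mathfrak l_0$-semisimple. Its weights differ from that of $\chi$ by sums of distinct odd roots, so all their coordinates are at least $m+n$. By (B3), $Z$ is semisimple. By (B2), its summands occur in $V^{\ot a(m+n)}$.

We have isomorphisms
$$Z\ot V^{\ot d}\cong U(\mathfrak l)\ot_{U(\mathfrak l_0)}(\chi\ot V^{\ot d}).$$
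Through them the even $\mathfrak l_0$-endomorphisms of $V^{\ot d}$ act $\mathfrak l$-linearly on $Z\ot V^{\ot d}$. This action extends that of the symmetric group and is compatible with adding copies of $V$ on the right.

Let $\sigma$ correspond to the parity operator of $V$. The identities in (1) and (2) hold for the parity operator itself, because the even and odd parts of $V$ have dimensions $m$ and $n$. Hence they hold for $\sigma$.
\end{proof}

\end{document}
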